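\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\wick}[1]{\,{:}\,#1\,{:}\,}

\title{Sharp moment and tail estimates for weighted $V$-statistics\\ of nonstationary time series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study weighted $V$-statistics of any order with arbitrary, possibly vector-valued, weights at a fixed sample size. For product kernels and independent variables with regularly growing moments, we determine all moments and tails up to constants. This proves the estimates conjectured by Adamczak and Lata{\l}a for chaoses with log-concave tails, including Rademacher chaoses of every order, and by Adamczak, Lata{\l}a and Meller for Gaussian chaoses in Banach spaces. We then pass to dependent data without logarithmic losses. The upper bounds hold for nonlinear nonstationary series under physical dependence. For Markov chains with transition densities bounded above and below, every statistic lies in convex order between two explicit statistics of independent data. Applications are given to nonparametric estimation and spectral analysis.
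\end{abstract}

\section{Introduction}

Let $X_1,\dots,X_n$ be a nonstationary time series, write $[n]=\{1,\dots,n\}$, and let
\begin{equation}\label{eq:V}
V_n=\sum_{i\in[n]^d}W(i)\,H(X_{i_1},\dots,X_{i_d}).
\end{equation}
With $d=2$ this covers kernel estimators of time-varying parameters, $L^2$ specification tests, periodograms and lag-window spectral estimates. Polyspectra require $d\ge3$. Zhou (2014) found the limit laws of \eqref{eq:V} for $d=2$, smooth weights and geometrically decaying dependence.

A limit law describes one statistic at a fixed probability level. Simultaneous bands, multiple tests and bandwidth selection involve levels that shrink with $n$, as well as maxima over families of weights. Such a maximum is the norm of \eqref{eq:V} when $W$ takes values in $\ell^\infty$. We therefore allow weights in any normed space and ask: \emph{how large is $V_n-\E V_n$ with probability $e^{-p}$, as a function of $W$ and $p$?} We prove three theorems, none of which places any condition on the weights.

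Theorem \ref{thm:ind} answers the question, up to constants, for product kernels and independent variables whose moments satisfy a doubling condition. Theorem \ref{thm:phys} shows that the same expression bounds the statistics of a nonlinear nonstationary series. Theorem \ref{thm:markov} gives a two-sided reduction from a class of Markov chains to independent data, for arbitrary measurable kernels. For $d=2$ it says that $V_n-\E V_n$ has, up to constants, the same moments as it would have if the observations were independent.

The main idea behind Theorem \ref{thm:ind} is as follows. The norm of a multilinear form $S$ equals $\varphi(S)$ for a linear functional $\varphi$ that depends on all the variables. Suppose that all arguments of $S$ but one are fixed. If each functional is divided by its own $p$th moment plus the conditional mean of the norm, one obtains an inequality that holds for all functionals at once. It lets us replace the free argument by an independent copy while $\varphi$ stays unchanged. After $d$ replacements $\varphi$ is independent of the form, and the problem is scalar. A scalar form of order $d$ is in turn a vector-valued form of order $d-1$, so an induction closes.

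For independent data the question goes back to Hanson and Wright (1971). Two-sided estimates were obtained by Gluskin and Kwapie\'n (1995) and Lata{\l}a (1997) for sums, by Lata{\l}a (1999) for order two with log-concave tails, and by Lata{\l}a (2006) for real Gaussian chaoses of any order. Aden-Ali (2025) gave a short PAC-Bayesian proof of the last result. Adamczak and Lata{\l}a (2012) proposed a formula for all log-concave tails. They proved it for $d\le3$ and for exponential variables, and left the general case, including Rademacher variables, open. Kolesko and Lata{\l}a (2015) treated log-convex tails, and Meller (2019) treated doubling moments for $d=2$.

For vector-valued Gaussian chaoses, the bounds in Arcones and Gin\'e (1993) involve expected suprema over products of balls, which are rarely computable. Adamczak, Lata{\l}a and Meller (2020, 2021) conjectured that these suprema can be moved outside the expectation. They proved this in special spaces, and up to logarithms for $d=2$. Theorem \ref{thm:ind} proves both conjectured formulas. Its starting point is the case $d=1$, due to Lata{\l}a and Strzelecka (2018). The normalization described above is the one used for ratio-type empirical processes; see Gin\'e and Koltchinskii (2006).

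Less is known for dependent data. Adamczak (2015) and Adamczak and Wolff (2015) obtained upper bounds from concentration or Sobolev-type inequalities for the joint law. Shen, Han and Witten (2020) treated smooth kernels under mixing, and Duchemin, De Castro and Lacour (2023) treated order two for uniformly ergodic Markov chains; these bounds carry logarithmic factors. Zhang and Wu (2021) studied covariance and spectral estimates under physical dependence. Gaussian approximations such as those of Huang, Austern and Orbanz (2024) and Liu, Yang and Zhou (2025) have additive errors, and so do not reach exponentially small probabilities. We know of no earlier two-sided estimate for arbitrary weights and kernels under dependence. Our estimates have unspecified constants, so they give orders of magnitude rather than critical values.

Section \ref{sec:pre} defines the norms and the time series models. Sections \ref{sec:ind} and \ref{sec:dep} state the results for independent and dependent data. Section \ref{sec:app} contains applications, and Section \ref{sec:proofs} contains the proofs.

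\section{Preliminaries}\label{sec:pre}

Let $(\B,|\cdot|)$ be a real normed space. We may take it to be finite-dimensional, since no constant depends on it. For a random element $Y$ of $\B$, put $\|Y\|_p=(\E|Y|^p)^{1/p}$. The Euclidean norm of an array is $|\cdot|_2$, and the operator norm of a matrix is $|\cdot|_{\rm op}$. For $i\in[n]^d$ and $I\subset[d]$, write $i_I=(i_k)_{k\in I}$. Positive constants $c,C$ may change between occurrences, and $a\asymp b$ means $cb\le a\le Cb$.

\subsection{A norm on the weights}

Let $\xi^k_j$, $k\in[d]$, $j\in[n]$, be independent centered variables with variance one and all moments finite. Write $\xi^k=(\xi^k_j)_j$. For $W:[n]^d\to\B$ define the decoupled statistic
\[
S(W)=\sum_{i\in[n]^d}W(i)\,\xi^1_{i_1}\cdots\xi^d_{i_d}.
\]
Put $m^k_j(q)=\|\xi^k_j\|_q$ for $q\ge2$ and $m^k_j(q)=\sqrt{q/2}$ for $0\le q\le2$. For nonempty $I\subset[d]$ and $p\ge2$, let $K_I(p)$ be the set of real arrays $x=(x(i_I))$ with the following property: for some $k\in I$ and some $q_1,\dots,q_n\ge0$ with $\sum_jq_j\le p$,
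\begin{equation}\label{eq:K}
\Big(\sum_{i_I:\,i_k=j}x(i_I)^2\Big)^{1/2}\le m^k_j(q_j),\qquad j\in[n].
\end{equation}
Thus a budget $p$ is shared among the slices of $x$ in one direction. Define
\begin{equation}\label{eq:norm}
\tn{W}_p=\max_{I_0,\dots,I_r}\ \sup_{x^l\in K_{I_l}(p)}\
\E\Big|\sum_{i\in[n]^d}W(i)\prod_{l=1}^rx^l(i_{I_l})\prod_{k\in I_0}\xi^k_{i_k}\Big|.
\end{equation}
The maximum runs over $r\ge0$ and all partitions of $[d]$ into $I_0,I_1,\dots,I_r$, where only $I_0$ may be empty.

For $\B=\R$ it is enough to take $I_0=\emptyset$. Indeed, the expectation is at most the Euclidean norm of the coefficients of $\prod_{k\in I_0}\xi^k_{i_k}$, and $K_{I_0}(2)$ contains the Euclidean unit ball. In the real case \eqref{eq:norm} is therefore a deterministic optimization problem.

\subsection{Nonstationary time series models}

Let $(\varepsilon_t)_{t\in\mathbb Z}$ be independent and let $X_t=G_t(\dots,\varepsilon_{t-1},\varepsilon_t)$. The measurable maps $G_t$ may vary arbitrarily with $t$ and $n$, so the piecewise locally stationary models of Zhou (2014) are included. For a real function $Z_t$ of $(\varepsilon_s)_{s\le t}$, let $Z_{t,l}$ be the result of replacing $\varepsilon_{t-l}$ by an independent copy. The physical dependence measure of Wu (2005) is $\delta_Z(l,q)=\max_t\|Z_t-Z_{t,l}\|_q$.

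Under dependence, products are centered by Wick's rule; see Giraitis and Surgailis (1986). The Wick product $\wick{Y_1\cdots Y_r}$ is the coefficient of $a_1\cdots a_r$ in the formal series $e^{\sum a_kY_k}/\E e^{\sum a_kY_k}$. For instance, $\wick{Y_1Y_2}=Y_1Y_2-\E Y_1Y_2$ for centered variables. The definition shows that Wick products are multilinear, have mean zero, are unchanged when constants are added to the $Y_k$, and factorize over independent groups. It also gives
\begin{equation}\label{eq:wick}
\prod_{k=1}^rY_k=\sum_{J\subset[r]}\E\Big[\prod_{k\notin J}Y_k\Big]\wick{\prod_{k\in J}Y_k},
\qquad
\|\wick{Y_1\cdots Y_r}\|_q\le C_r\prod_{k=1}^r\|Y_k\|_{rq}.
\end{equation}

\section{Independent data}\label{sec:ind}

We use one condition.
\begin{itemize}
\item[(A1)] There is $\alpha\ge2$ such that $\|\xi^k_j\|_{2q}\le\alpha\|\xi^k_j\|_q$ for all $k$, $j$ and $q\ge2$.
\end{itemize}
Symmetric variables with log-concave tails satisfy (A1) with a universal $\alpha$. Weibull tails of any positive shape parameter are also allowed. The variables need not be identically distributed.

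\begin{theorem}\label{thm:ind}
Under \textup{(A1)} there is $C=C(d,\alpha)$ such that, for every $n$, $\B$, $W$ and $p\ge2$,
\begin{equation}\label{eq:main}
C^{-1}\tn{W}_p\le\|S(W)\|_p\le C\tn{W}_p.
\end{equation}
Moreover,
\begin{equation}\label{eq:tails}
\p\big(|S(W)|>C\tn{W}_p\big)\le e^{-p},\qquad
\p\big(|S(W)|\ge C^{-1}\tn{W}_p\big)\ge e^{-Cp}.
\end{equation}
\end{theorem}

Suppose that $W$ is symmetric and vanishes whenever two indices coincide, and that $\xi^1,\dots,\xi^d$ have the same law. The decoupling inequalities of de la Pe\~na (1992) state that
\begin{equation}\label{eq:dec}
\Big\|\sum_iW(i)\,\xi^1_{i_1}\cdots\xi^1_{i_d}\Big\|_p\asymp\|S(W)\|_p,
\end{equation}
with constants depending only on $d$. Hence Theorem \ref{thm:ind} also covers ordinary weighted $U$-statistics with product kernels. Condition (A1) is natural for arbitrary $\B$: Lata{\l}a and Strzelecka (2018) showed that, for i.i.d.\ variables, it is necessary for their inequality in the case $d=1$.

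\begin{example}[Log-concave tails]
For Rademacher variables, $K_I(p)$ consists of the arrays with $|x|_2^2\le p/2$ whose slices in some direction all have norm at most one. For general log-concave tails, $\|\xi^k_j\|_q$ is comparable to the upper $e^{-q}$-quantile of $|\xi^k_j|$ when $q\ge2$. Thus for $\B=\R$, \eqref{eq:main} is the formula of Adamczak and Lata{\l}a (2012), now for every $d$.
\end{example}

\begin{example}[Gaussian variables]
Here $K_I(p)$ lies between two constant multiples of the Euclidean ball of radius $\sqrt p$, and \eqref{eq:main} is the conjecture of Adamczak, Lata{\l}a and Meller (2021). Let $d=2$, let $\mathcal W$ be a finite family of symmetric matrices, and let $g,g'$ be independent standard Gaussian vectors. Viewing $\mathcal W$ as one array with values in $\ell^\infty$, we get
\begin{equation}\label{eq:HW}
\tn{\mathcal W}_p\asymp\E\max_{W\in\mathcal W}|g^\top Wg'|
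+\sqrt p\sup_{|x|_2\le1}\E\max_{W\in\mathcal W}|x^\top Wg|
+\sqrt p\max_{W\in\mathcal W}|W|_2+p\max_{W\in\mathcal W}|W|_{\rm op}.
\end{equation}
For a single matrix, symmetric or not, $\tn{W}_p\asymp\sqrt p\,|W|_2+p|W|_{\rm op}$.
\end{example}

\section{Nonstationary time series}\label{sec:dep}

\subsection{Physical dependence}

Let $Z^1,\dots,Z^d$ be real series driven by the same innovations, for instance $Z^k_t=f_k(X_t)$. Fix a symmetric variable $\xi$ of variance one that satisfies (A1). In this subsection the $\xi^k_j$ are independent copies of $\xi$.
\begin{itemize}
\item[(A2)] For each $k$ we have $\delta_{Z^k}(l,q)\le\theta_k(l)\|\xi\|_q$ for all $l\ge0$ and $q\ge2$, where $\Theta_k=\sum_{l\ge0}(l+1)^d\theta_k(l)<\infty$.
\end{itemize}
The variable $\xi$ sets the tail scale of the series. Polynomial decay of dependence is enough, and no relation between the maps $G_t$ at different times is required.

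\begin{theorem}\label{thm:phys}
Under \textup{(A2)} there is $C=C(d,\alpha)$ such that, for every $W$ and $p\ge2$,
\[
\Big\|\sum_{i\in[n]^d}W(i)\wick{Z^1_{i_1}\cdots Z^d_{i_d}}\Big\|_p\le C\,\Theta_1\cdots\Theta_d\,\tn{W}_p .
\]
\end{theorem}

Diagonal and near-diagonal weights are allowed. For Gaussian $\xi$ and $d=2$, Theorem \ref{thm:phys} and \eqref{eq:HW} give a uniform Hanson--Wright inequality for nonlinear nonstationary series.

The theorem is an upper bound, but it is attained by any series observed with noise. Let every $Z^k_t$ equal $Z^0_t+e_t$, where the $e_t$ are independent copies of $\xi$, independent of $Z^0$. Let $W$ be as in \eqref{eq:dec}. The conditional expectation of the statistic given $e$ is $\sum_iW(i)e_{i_1}\cdots e_{i_d}$, whose $L^p$ norm is at least $c\tn{W}_p$.

General kernels are handled through integral representations, as in the Fourier approach of Zhou (2014).

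\begin{corollary}\label{cor:kernel}
Let $H(x_1,\dots,x_d)=\int\prod_kf_k(x_k,\omega)\,\varrho(d\omega)$ for a signed measure $\varrho$. Suppose that the series $Z^k_t(\omega)=f_k(X_t,\omega)$ satisfy \textup{(A2)} with constants $\Theta_k(\omega)$, and that $\prod_k\max_t\|Z^k_t(\omega)\|_d$ is $|\varrho|$-integrable. Put
\[
W_{J,\omega}(i_J)=\sum_{i_{[d]\setminus J}}W(i)\,\E\prod_{k\notin J}Z^k_{i_k}(\omega).
\]
Then, for $p\ge2$,
\[
\|V_n-\E V_n\|_p\le C\sum_{\emptyset\ne J\subset[d]}\int\tn{W_{J,\omega}}_p\prod_{k\in J}\Theta_k(\omega)\,|\varrho|(d\omega).
\]
Suppose in addition that $H$ is degenerate, meaning that it integrates to zero in each argument against the law of each $X_t$. Then the $Z^k_t$ may be centered in the definition of $W_{J,\omega}$. For $d=2$ only the term with $\tn{W}_p$ remains.
\end{corollary}

\begin{example}\label{ex:AR}
Let $X_t=g_t(X_{t-1})+\varepsilon_t$, where each $g_t$ is Lipschitz with constant $\gamma<1$, $\sup_t|g_t(0)|<\infty$ and $\|\varepsilon_t\|_q\le C\|\xi\|_q$. Then (A2) holds for $X$ with $\theta(l)=C\gamma^l$. For $\cos(uX_t)$ and $\sin(uX_t)$ it holds with $\theta(l)=C\min(1,|u|\gamma^l)$, so that $\Theta\le C\log^{d+1}(2+|u|)$. Hence Corollary \ref{cor:kernel} applies to every kernel $H(x)=\int g(u)e^{\sqrt{-1}\langle u,x\rangle}\,du$ with $\int(1+|u|_2^\eta)|g(u)|\,du<\infty$ for some $\eta>0$.
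\end{example}

\subsection{Markov chains}

For Markov chains we obtain matching bounds with no condition on the kernel. Let $X=(X_1,\dots,X_n)$ be a Markov chain on a Polish space, not necessarily homogeneous, with law $P$ and marginals $\mu_t$.
\begin{itemize}
\item[(A3)] The law of $X_t$ given $X_{t-1}=x$ has a density $q_t(x,\cdot)$ with respect to $\mu_t$, and $\kappa^{-1}\le q_t\le\kappa$ for some $\kappa>1$.
\end{itemize}
This holds if the transition densities with respect to any reference probability are bounded above and below. It also holds for $(s_t,e_t)$, where $(s_t)$ is such a chain and $(e_t)$ is an independent noise sequence. Regime-switching models with unbounded observations are therefore covered.

Let $X^*$ have law $\mu=\bigotimes_t\mu_t$. For $A\subset[n]$ let $P_{A^c}$ be the law of $(X_t)_{t\notin A}$. Given a $\B$-valued function $V$ of the sample, define
\[
V_A(y_A)=\int V\,d\Big(\bigotimes_{t\in A}(\delta_{y_t}-\mu_t)\otimes P_{A^c}\Big),
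\qquad V^*_\rho(y)=\sum_{A\subset[n]}\rho^{|A|}V_A(y_A).
\]
Then $V_\emptyset=\E V(X)$, and each $V_A$ is completely degenerate under $\mu$.

\begin{theorem}\label{thm:markov}
Under \textup{(A3)} there is $\rho_0=\rho_0(\kappa)>0$ such that, for $0<\rho\le\rho_0$, every bounded measurable $V$ and every convex $\Phi:\B\to\R$,
\[
\E\Phi\big(V^*_\rho(X^*)\big)\le\E\Phi\big(V(X)\big)\le\E\Phi\big(V^*_{1/\rho}(X^*)\big).
\]
\end{theorem}

The constant $\rho_0$ depends neither on $n$ nor on the order of $V$.

\begin{corollary}\label{cor:markov}
Assume \textup{(A3)} and let $p\ge2$. Let $V$ be a sum of terms in $L^p$, each involving at most $d$ observations. Put $V^{(k)}=\sum_{|A|=k}V_A(X^*_A)$. The following hold with constants depending only on $d$ and $\kappa$, and in \textup{(iii)} also on $\alpha$.
\begin{itemize}
\item[\textup{(i)}] $\|V(X)-\E V(X)\|_p\asymp\sum_{k=1}^d\|V^{(k)}\|_p$.
\item[\textup{(ii)}] If $d=2$, then $\|V(X)-\E V(X)\|_p\asymp\|V(X^*)-\E V(X^*)\|_p$.
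\item[\textup{(iii)}] Let $H(x)=\prod_kf(x_k)$, and let $W$ be as in \eqref{eq:dec}. Suppose that $f(X_t)$ has standard deviation $\sigma_t>0$ and that the standardized variables satisfy \textup{(A1)}. Use their laws to define \eqref{eq:norm}, and put
\[
W_k(i_1,\dots,i_k)=\sigma_{i_1}\cdots\sigma_{i_k}\sum_{i_{k+1},\dots,i_d}W(i)\,\E\prod_{l>k}f(X_{i_l}).
\]
Then \eqref{eq:main} and \eqref{eq:tails} hold for $V_n-\E V_n$, with $\sum_{k=1}^d\tn{W_k}_p$ in place of $\tn{W}_p$.
\end{itemize}
\end{corollary}

Parts (i) and (ii) allow kernels that are discontinuous or depend on the indices. Moment inequalities for independent data, such as those of Gin\'e, Lata{\l}a and Zinn (2000) and Adamczak (2006), therefore transfer to these chains with only a change of constants.

\section{Applications}\label{sec:app}

In this section $\xi$ is standard Gaussian and $d=2$.

\subsection{Nonparametric estimation}

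Let $K$ be continuously differentiable with support $[-1,1]$. Local estimates of the time-varying parameter $\iint H\,dF_t\,dF_t$, where $F_t$ is the marginal law at rescaled time $t$, are built from
\[
V_n(t)=\frac1{(nb)^2}\sum_{j,k=1}^nK\Big(\frac{j/n-t}b\Big)K\Big(\frac{k/n-t}b\Big)H(X_j,X_k).
\]

\begin{proposition}\label{prop:np}
Let $H$ be as in Corollary \ref{cor:kernel}, with $|f_k|\le1$ and $\int(1+\Theta_1)(1+\Theta_2)\,d|\varrho|\le C$. For $1/n\le b\le1$ and $p\ge2$, put $r=(p+\log(1/b))/(nb)$. Then
\[
\Big\|\sup_{0\le t\le1}|V_n(t)-\E V_n(t)|\Big\|_p\le C(\sqrt r+r).
\]
If $H$ is degenerate, the bound is $Cr$.
\end{proposition}

\subsection{Spectral analysis}

For an integer $1\le\ell\le n$ and a bounded function $a$ supported on $[-1,1]$, let
\[
\hat f(\lambda)=\frac1{2\pi n}\sum_{j,k=1}^na\Big(\frac{j-k}\ell\Big)\cos((j-k)\lambda)X_jX_k .
\]

\begin{proposition}\label{prop:spec}
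Let $X$ be centered and satisfy \textup{(A2)}. For $p\ge2$ put $r=\ell(p+\log\ell)/n$. Then
\[
\Big\|\sup_{0\le\lambda\le\pi}|\hat f(\lambda)-\E\hat f(\lambda)|\Big\|_p\le C(\sqrt r+r).
\]
\end{proposition}

Both propositions hold at every bandwidth, with constants independent of $n$, $p$ and the bandwidth. Taking $\ell=n$ and $a=1$ on $[-1,1]$ gives the periodogram.

\section{Proofs}\label{sec:proofs}

Until the end of the proof of Theorem \ref{thm:phys}, constants depend only on $d$ and $\alpha$. Multiplying the $\xi^k_j$ by independent signs leaves the $m^k_j$ unchanged. By the symmetrization inequality it changes $\|S(W)\|_p$ and $\tn{W}_p$ by factors of at most $2^d$. We may thus assume that the $\xi^k_j$ are symmetric when proving \eqref{eq:main}.

We record some consequences of (A1). With $\nu=\log_2\alpha\ge1$, each $m=m^k_j$ is continuous and nondecreasing, and $m(\lambda q)\le\alpha\lambda^\nu m(q)$ for $\lambda\ge1$ and $q\ge0$. Hence
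\begin{equation}\label{eq:double}
m(q)\le\alpha q^\nu\quad(q\ge2),\qquad \tn{W}_{\lambda p}\le(\alpha\lambda^\nu)^d\,\tn{W}_p .
\end{equation}
The Paley--Zygmund inequality gives $C_1\ge1$ such that
\begin{equation}\label{eq:PZ}
\p\big(|\xi^k_j|\ge m^k_j(q)/2\big)\ge e^{-C_1q},\qquad q\ge2.
\end{equation}
If $G=S(w)$ is a real statistic of order at most $d$, then
\begin{equation}\label{eq:hyper}
\|G\|_4\le C|w|_2\le C\|G\|_1 .
\end{equation}
For order one the first bound follows by expanding the fourth power. Minkowski's inequality extends it to higher orders. The second bound then follows from H\"older's inequality, since $\|G\|_2=|w|_2$.

We use the following theorem of Lata{\l}a and Strzelecka (2018, Theorem 1.1). If $\xi=(\xi_1,\dots,\xi_n)$ has independent centered coordinates satisfying (A1), then for every bounded nonempty $T\subset\R^n$ and $r\ge1$,
\begin{equation}\label{eq:LS}
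\Big\|\sup_{t\in T}|\langle t,\xi\rangle|\Big\|_r\le C(\alpha)\Big(\E\sup_{t\in T}|\langle t,\xi\rangle|+\sup_{t\in T}\|\langle t,\xi\rangle\|_r\Big).
\end{equation}

In the next two lemmas we fix $k$ and omit it. Write $K(p)=K_{\{k\}}(p)$ and define a norm on $\R^n$ by
\[
N_p(a)=\sup_{x\in K(p)}\langle a,x\rangle=\sup\Big\{\sum_j|a_j|m_j(q_j):q_j\ge0,\ \sum_jq_j\le p\Big\}.
\]
The first lemma is a form of the known estimates for sums (Lata{\l}a, 1997). We include a proof for completeness.

\begin{lemma}\label{lem:sum}
For $p\ge2$, $\|\langle a,\xi\rangle\|_p\asymp N_p(a)$.
\end{lemma}

\begin{proof}
We may assume $a_j\ge0$. For the lower bound, fix $(q_j)$ with sum at most $p$. If $q_j\le2$, let $z_j=1+\sqrt{q_j/2}\,\operatorname{sgn}\xi_j$. Otherwise let $z_j$ be the indicator of $\{\xi_j\ge m_j(q_j)/2\}$ divided by its probability. By \eqref{eq:PZ} and \eqref{eq:hyper},
\[
z_j\ge0,\qquad\E z_j=1,\qquad\E z_j^2\le e^{Cq_j},\qquad\E z_j\xi_j\ge c\,m_j(q_j).
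\]
The product $z=\prod_jz_j$ satisfies $\|z\|_{p/(p-1)}\le\|z\|_2^{2/p}\le C$. Hence $c\sum_ja_jm_j(q_j)\le\E z\langle a,\xi\rangle\le C\|\langle a,\xi\rangle\|_p$.

For the upper bound, \eqref{eq:double} allows us to take $p$ even. Normalize so that $N_p(a)=p$. Let
\[
c_j=\max_{0\le q\le p}\big(a_jm_j(q)-2q\big)\ge0,
\]
attained at $q_j$. If $\sum_jq_j>p$, some subfamily has sum in $(p/2,p]$. This would give $N_p(a)>p$, because $a_jm_j(q_j)\ge2q_j$. Therefore $\sum_jq_j\le p$, and so $\sum_jc_j\le p$.

By the multinomial formula,
\[
\E\langle a,\xi\rangle^p\le p!\,(8e)^p\prod_j(1+P_j),\qquad
P_j=\sum_{s=2,4,\dots,p}\frac{(a_jm_j(s))^s}{(8e)^s\,s!}.
\]
Suppose first that $a_jm_j(s)\le4s$ for all these $s$. Then $a_j\le8$, and the choice $q=a_j^2/32$ shows $c_j\ge a_j^2/16$. Also $P_j\le a_j^2\sum_sm_j(s)^22^{-s}\le Cc_j$. In the opposite case $c_j\ge4$, and $(a_jm_j(s))^s/s!\le e^{c_j+2s}$ gives $P_j\le e^{c_j}$. In both cases $1+P_j\le e^{Cc_j}$. Thus $\|\langle a,\xi\rangle\|_p\le Cp$.
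\end{proof}

\begin{lemma}\label{lem:mean}
Let $G$ be any random vector in $\R^n$ with $\|G_j\|_4\le\sigma_j$. For $p\ge2$,
\[
\E N_p(G)\le C\Big(N_p(\sigma)+\sup_{x\in K(p)}\|\langle x,G\rangle\|_p\Big).
\]
\end{lemma}

\begin{proof}
Relabel so that $\sigma_1\ge\sigma_2\ge\cdots$, and put $\sigma_j=G_j=0$ for $j>n$. Let $L=N_p(\sigma)$, $h=\lfloor p/2\rfloor$ and $s^2=\sum_{j>h}\sigma_j^2$. Then
\begin{equation}\label{eq:sig}
\sum_{j\le h}\sigma_j\le L,\qquad s\le L/\sqrt h,\qquad \sigma_j^2\le2L^2/(pj)\quad(j\ge p/2).
\end{equation}
For the first bound, give budget $2$ to each of the first $h$ indices. For the third, give budget $p/j$ to each of the first $j$ indices. The second follows from the first if $s\le\sqrt h\,\sigma_h$. Otherwise it follows by taking $x_j=\sqrt h\,\sigma_j/s\le1$ for $j>h$.

Given $(q_j)$ with sum at most $p$, we split $\sum_jm_j(q_j)|G_j|$ into three parts.

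(a) The indices with $q_j\le2$ contribute at most $\sum_{j\le h}|G_j|+\sqrt p\,(\sum_{j>h}G_j^2)^{1/2}$. By \eqref{eq:sig} this has mean at most $CL$.

(b) There are at most $p$ indices with $2<q_j<\log(j/p)$, and they all exceed $p$. By \eqref{eq:double} and H\"older's inequality they contribute at most
\[
\alpha p^{3/4}\Big(\sum_{j>p}\log^{4\nu}(j/p)\,G_j^4\Big)^{1/4}.
\]
Since $\sum_{j>p}j^{-2}\log^{4\nu}(j/p)\le C/p$, the mean is at most $CL$ by \eqref{eq:sig}.

(c) At the remaining indices, round $q_j$ down to an integer; this changes $m_j(q_j)$ by a bounded factor. Their contribution is then at most $C\max_{x\in F}\langle x,G\rangle$. Here $F\subset K(p)$ consists of the vectors $x_j=\pm m_j(k_j)$, where the $k_j$ are integers with sum at most $p$, and each is either $0$ or at least $u_j=\max(2,\log(j/p)-1)$. We have
\[
|F|\le e^{2p}\prod_j\Big(1+2\sum_{k\ge u_j}e^{-2k}\Big)\le e^{2p}\exp\Big(C\sum_j\min(1,p^2/j^2)\Big)\le e^{Cp}.
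\]
Hence the maximum has mean at most $|F|^{1/p}\sup_{x\in K(p)}\|\langle x,G\rangle\|_p$, which is of the required size.

None of the three bounds depends on $(q_j)$, so the lemma follows.
\end{proof}

The next lemma is the key step. Let $\E_k$ denote integration over $\xi^k$ alone, and let $\varphi$ range over the unit ball of the dual of $\B$.

\begin{lemma}\label{lem:key}
For $S=S(W)$ and $p\ge2$,
\[
\|S\|_p\le C\Big(\sum_{k=1}^d\big\|\E_k|S|\big\|_{2^dp}+\sup_\varphi\|\varphi(S)\|_{2^dp}\Big).
\]
\end{lemma}

\begin{proof}
Regard $S$ as a multilinear function of $\xi^1,\dots,\xi^d$. Let $\tilde\xi^1,\dots,\tilde\xi^d$ be independent copies, and put
\[
S_k=S(\tilde\xi^1,\dots,\tilde\xi^k,\xi^{k+1},\dots,\xi^d).
\]
Choose a measurable function $\varphi_*$ of $(\xi^1,\dots,\xi^d)$, with values in the dual unit ball, such that $\varphi_*(S_0)=|S_0|$.

Fix $k\in[d]$ and $r=2^kp$. Let $Y$ denote the $d-1$ arguments common to $S_{k-1}$ and $S_k$, so that $S_{k-1}=S(\xi^k,Y)$ and $S_k=S(\tilde\xi^k,Y)$. For deterministic $y$ and $\varphi$ put
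\[
M(y)=\E|S(\xi^k,y)|,\qquad w(\varphi,y)=\|\varphi(S(\xi^k,y))\|_r,\qquad
\Lambda(x,y)=\sup_\varphi\frac{|\varphi(S(x,y))|}{M(y)+w(\varphi,y)}.
\]
If $M(y)=0$, then $S(\cdot,y)=0$ and we set $\Lambda=0$.

For fixed $y$, $\Lambda(\cdot,y)$ is a supremum of absolute values of linear forms. We have $\E\Lambda(\xi^k,y)\le1$, and each of these forms has $L^r$ norm at most one. So \eqref{eq:LS} gives $\|\Lambda(\xi^k,y)\|_r\le C$. Since $Y$ is independent of $\xi^k$, also $\|\Lambda(\xi^k,Y)\|_r\le C$.

The definition of $\Lambda$ involves all functionals, so it applies to the random one:
\[
|\varphi_*(S_{k-1})|\le\Lambda(\xi^k,Y)\big(M(Y)+w(\varphi_*,Y)\big).
\]
Since $\tilde\xi^k$ is independent of $(\varphi_*,Y)$, we have $\|w(\varphi_*,Y)\|_r=\|\varphi_*(S_k)\|_r$. Moreover, $M(Y)$ has the law of $\E_k|S|$. The Cauchy--Schwarz inequality now yields
\[
\|\varphi_*(S_{k-1})\|_{2^{k-1}p}\le C\Big(\big\|\E_k|S|\big\|_{2^kp}+\|\varphi_*(S_k)\|_{2^kp}\Big).
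\]
Iterate this over $k=1,\dots,d$. Finally, $S_d$ is independent of $\varphi_*$, so $\|\varphi_*(S_d)\|_{2^dp}\le\sup_\varphi\|\varphi(S)\|_{2^dp}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ind}]
\emph{Upper bound.} We use induction on $d$, simultaneously for all normed spaces. The case $d=0$ is trivial. Assume that the bound holds for all orders below $d$.

First let $\B=\R$. Write $S=\langle S',\xi^d\rangle$, where $S'$ is an $\R^n$-valued statistic of order $d-1$. Let $N_p$ be the norm associated with $\xi^d$. Conditionally on $S'$, Lemma \ref{lem:sum} gives $\|S\|_p\le C\|N_p(S')\|_p$. By the induction hypothesis in the space $(\R^n,N_p)$, it is enough to bound $\E N_p(G)$, where
\[
G_j=\sum_{i:\,i_d=j}W(i)\prod_{l=1}^rx^l(i_{I_l})\prod_{k\in I_0}\xi^k_{i_k},
\]
$I_0,\dots,I_r$ is a partition of $[d-1]$, and $x^l\in K_{I_l}(p)$.

Let $w_j$ be the coefficient array of $G_j$ as a form in $(\xi^k)_{k\in I_0}$. By \eqref{eq:hyper}, Lemma \ref{lem:mean} applies with $\sigma_j=C|w_j|_2$. We bound its two terms.

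For the first, $\sum_jm^d_j(q_j)|w_j|_2=\sum_j\langle w_j,x_j\rangle$, where $x_j$ is the multiple of $w_j$ of norm $m^d_j(q_j)$, or zero if $w_j=0$. The $x_j$ are the slices of an element of $K_{I_0\cup\{d\}}(p)$. Hence $N_p(\sigma)\le C\tn{W}_p$.

For the second, let $x\in K_{\{d\}}(p)$. Then $\langle x,G\rangle$ is a real statistic of order $|I_0|<d$. Every term in its norm \eqref{eq:norm} is a term in $\tn{W}_p$. So the induction hypothesis gives $\|\langle x,G\rangle\|_p\le C\tn{W}_p$. This proves the real case of order $d$.

For general $\B$, apply Lemma \ref{lem:key}. By the real case, $\|\varphi(S)\|_{2^dp}\le C\tn{W}_{2^dp}$. The variable $\E_k|S|$ is the norm of a statistic of order $d-1$ with values in $L^1(\xi^k;\B)$. The terms in its norm \eqref{eq:norm} are exactly the terms in the norm of $W$ with $k\in I_0$. So $\|\E_k|S|\|_{2^dp}\le C\tn{W}_{2^dp}$ by the induction hypothesis. Now \eqref{eq:double} completes the induction.

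\emph{Lower bound.} The argument follows Adamczak and Lata{\l}a (2012). Fix a partition and arrays $x^l$ as in \eqref{eq:norm}. Regard $S$ as a statistic in $(\xi^k)_{k\notin I_0}$ with values in $L^1((\xi^k)_{k\in I_0};\B)$. By Jensen's inequality this does not increase its $L^p$ norm. Apply a functional of norm one that norms the vector appearing in \eqref{eq:norm}. This reduces the claim to $\B=\R$ and $I_0=\emptyset$.

Let $k\in I_1$ and $(q_j)$ be as in \eqref{eq:K} for $x^1$, and write $S=\sum_j\xi^k_jG_j$. Let $w_j$ be the coefficient array of $G_j$ as a form in $(\xi^l)_{l\in I_1\setminus\{k\}}$. It is a function of the variables outside $I_1$. Lemma \ref{lem:sum}, Jensen's inequality and \eqref{eq:hyper} give
\[
\|S\|_p\ge c\Big\|\sum_jm^k_j(q_j)|G_j|\Big\|_p\ge c\Big\|\sum_jm^k_j(q_j)|w_j|_2\Big\|_p .
\]
By Cauchy--Schwarz, the last sum dominates the absolute value of the statistic obtained from $S$ by replacing $\prod_{l\in I_1}\xi^l_{i_l}$ with $x^1(i_{I_1})$. Repeating this for $I_2,\dots,I_r$ proves the lower bound.

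\emph{Tails.} The first bound in \eqref{eq:tails} is Markov's inequality. By \eqref{eq:main} and \eqref{eq:double}, $\|S\|_{2p}\le C\|S\|_p$. The second bound follows from the Paley--Zygmund inequality applied to $|S|^p$.
\end{proof}

For Theorem \ref{thm:phys} we need a standard comparison.

\begin{lemma}\label{lem:cx}
Let $\eta$ be symmetric with variance one and satisfy \textup{(A1)}. Let $U$ be centered with $\|U\|_q\le\|\eta\|_q$ for all $q\ge2$. Then $\E\Phi(U)\le\E\Phi(C\eta)$ for every convex $\Phi:\R\to[0,\infty)$.
\end{lemma}

\begin{proof}
For $q\ge2C_1$, Markov's inequality and \eqref{eq:PZ} give
\[
\p(|U|>e\|\eta\|_q)\le e^{-q}\le\p\big(|\eta|\ge\|\eta\|_{q/C_1}/2\big).
\]
Since $\|\eta\|_q\le C\|\eta\|_{q/C_1}$, the quantile coupling satisfies $|U|\le C(1+|\eta|)$. The function $\psi(t)=(\Phi(t)+\Phi(-t))/2$ is convex and nondecreasing on $[0,\infty)$. By symmetrization and convexity,
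\[
\E\Phi(U)\le\E\psi(2|U|)\le\tfrac12\psi(4C)+\tfrac12\E\psi(4C|\eta|).
\]
Since $\E|\eta|\ge c$, Jensen's inequality bounds the right side by $\E\psi(C'|\eta|)=\E\Phi(C'\eta)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:phys}]
Write $Z^k_t-\E Z^k_t=\sum_{l\ge0}D^k_{t,l}$, where
\[
D^k_{t,l}=\E[Z^k_t-Z^k_{t,l}\mid\varepsilon_{t-l},\dots,\varepsilon_t],\qquad \|D^k_{t,l}\|_q\le\theta_k(l)\|\xi\|_q .
\]
Fix lags $l_1,\dots,l_d$ and put $M=1+\max_kl_k$. Write $i_k=b_kM+r_k$ with $0\le r_k<M$, and fix the residues $r_k$. There are $M^d\le\prod_k(l_k+1)^d$ choices of residues. Put $D^k(b)=D^k_{bM+r_k,l_k}/\theta_k(l_k)$; lags with $\theta_k(l_k)=0$ contribute nothing. By multilinearity and Theorem \ref{thm:ind}, it suffices to prove
\begin{equation}\label{eq:goal}
\Big\|\sum_bW(bM+r)\wick{D^1(b_1)\cdots D^d(b_d)}\Big\|_p\le C\|S(W)\|_p .
\end{equation}
Here $W$ and $D^k$ are taken to be zero at times outside $[n]$, and the $\xi^k_j$ are defined for all integers $j$.

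Group the innovations into blocks $\{bM,\dots,bM+M-1\}$. Then $D^k(b)$ depends only on blocks $b-1$ and $b$. Join $k$ and $k'$ when $|b_k-b_{k'}|\le1$, and let $\mathcal C_1,\dots,\mathcal C_s$ be the connected components. Let $\beta_v=\min_{k\in\mathcal C_v}b_k$, and write $b_k=\beta_v+o_k$ for $k\in\mathcal C_v$. The number of possible patterns of components and offsets $o_k$ depends only on $d$, so we fix one pattern. The variable
\[
U_v(\beta)=\wick{\prod_{k\in\mathcal C_v}D^k(\beta+o_k)}
\]
is centered and depends on an interval $J_v(\beta)$ of at most $d+1$ blocks. A vector $(\beta_1,\dots,\beta_s)$ produces the chosen pattern exactly when the intervals $J_v(\beta_v)$ are pairwise disjoint. In that case the Wick product in \eqref{eq:goal} equals $\prod_vU_v(\beta_v)$. Denote the corresponding weight by $W'(\beta_1,\dots,\beta_s)$.

Colour the blocks independently and uniformly with colours $1,\dots,s$. Let $\chi_v(\beta)$ indicate that all of $J_v(\beta)$ has colour $v$. The mean of $\prod_v\chi_v(\beta_v)$ is $s^{-\sum_v|J_v|}$ if the intervals are disjoint, and zero otherwise. By Jensen's inequality it is enough to bound, for each fixed colouring, the $L^p$ norm of
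\[
\sum_{\beta_1,\dots,\beta_s}W'(\beta_1,\dots,\beta_s)\prod_v\chi_v(\beta_v)U_v(\beta_v).
\]
At the cost of another constant factor, restrict each $\beta_v$ to one residue class modulo $d+1$ by setting $\chi_v=0$ off that class. The variables $\chi_v(\beta)U_v(\beta)$ are now independent over all pairs $(v,\beta)$. By \eqref{eq:wick} and (A1),
\[
\|U_v(\beta)\|_q\le C\|\xi\|_q^{|\mathcal C_v|}=C\|\eta_v(\beta)\|_q,\qquad
\eta_v(\beta)=\prod_{k\in\mathcal C_v}\xi^k_{(\beta+o_k)M+r_k}.
\]
The $\eta_v(\beta)$ are independent and satisfy (A1) with constant $\alpha^d$. The sum is affine in each variable, so Lemma \ref{lem:cx} can be applied to one variable at a time. This bounds the norm by
\[
C\Big\|\sum_{\beta_1,\dots,\beta_s}W'(\beta_1,\dots,\beta_s)\prod_v\eta_v(\beta_v)\Big\|_p .
\]

The last sum consists of some of the terms of $S(W)$. To isolate them, multiply the factors of each $\eta_v(\beta)$ by signs that are uniform subject to having product one, independently over $(v,\beta)$. Multiply all other $\xi^k_j$ by independent uniform signs. The law of $S(W)$ is unchanged, and averaging over the signs leaves exactly the required terms. Jensen's inequality gives \eqref{eq:goal}.
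\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:kernel}]
For each $\omega$, expand $\prod_kZ^k_{i_k}(\omega)$ by \eqref{eq:wick}. The term $J=\emptyset$ gives the mean. Apply Theorem \ref{thm:phys} to the other terms and use Minkowski's integral inequality. If $H$ is degenerate, centering its $k$th argument with respect to the law of $X_{i_k}$ leaves it unchanged. Under the integral this centers $Z^k_{i_k}(\omega)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:markov}]
We construct two couplings. They play the role that Riesz products play in the comparison of Sidon and Rademacher sums (Pisier, 1978).

Write $\mu_A=\bigotimes_{t\in A}\mu_t$. Every finite signed measure $\pi$ on the sample space has a unique decomposition $\pi=\sum_A\pi_A\otimes\mu_{A^c}$ in which $\pi_A$ vanishes when any one coordinate is integrated out. Define
\[
(\pi*\pi')_A=\sum_{D\subset A}\pi_D\otimes\pi'_{A\setminus D},\qquad (T_\rho\pi)_A=\rho^{|A|}\pi_A .
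\]
The product $*$ is commutative and associative with unit $\mu$. Since $(\mu-P)_\emptyset=0$, the element $\mu-P$ is nilpotent, so $P$ has an inverse $P^{-1}$. Put
\[
L_y=P*T_\rho\delta_y=\E\bigotimes_t\big(\delta_{X_t}+\rho(\delta_{y_t}-\mu_t)\big),\qquad
Q_x=T_\rho(P^{-1}*\delta_x).
\]
Both have total mass one. For every $\rho>0$ we have $V^*_\rho(y)=\int V\,d(P*T_\rho\delta_y)$. Linearity therefore gives
\[
\int L_y\,\mu(dy)=P,\quad \int V\,dL_y=V^*_\rho(y),\qquad
\int Q_x\,P(dx)=\mu,\quad \int V^*_{1/\rho}\,dQ_x=V(x).
\]
If $L_y$ and $Q_x$ are nonnegative, these identities exhibit $V^*_\rho(X^*)$ as a conditional expectation of $V(X)$, and $V(X)$ as a conditional expectation of $V^*_{1/\rho}(X^*)$. The theorem then follows from Jensen's inequality. It remains to prove nonnegativity for small $\rho$.

\emph{Nonnegativity of $L_y$.} We have
\[
L_y=\sum_A\rho^{|A|}\delta_{y_A}\otimes\E\bigotimes_{t\notin A}(\delta_{X_t}-\rho\mu_t).
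\]
Every subsequence of $X$ is a chain satisfying (A3). So it suffices to show that $\E\bigotimes_{t=1}^n(\delta_{X_t}-\rho\mu_t)$ has a positive density with respect to $\mu$. At a point $z$, this density is the total mass of $\pi_n$, where $g_1\equiv1$ and
\[
\pi_t=g_t(z_t)\delta_{z_t}-\rho g_t\mu_t,\qquad g_{t+1}=\int q_{t+1}(x,\cdot)\,\pi_t(dx).
\]
Let $\rho\le1/(8\kappa^3)$. Suppose that $a=\int g_t\,d\mu_t>0$ and $g_t\ge a/(2\kappa)$, which is true for $t=1$. Then $\pi_t$ has mass $a'\ge a/(4\kappa)$, and its negative part has mass at most $\rho a\le a'/(2\kappa^2)$. It follows that $\int g_{t+1}\,d\mu_{t+1}=a'$ and
\[
g_{t+1}\ge a'/\kappa-\kappa a'/(2\kappa^2)=a'/(2\kappa).
\]
By induction all the masses are positive.

\emph{A bound on cumulant densities.} Fix $z$. Let $p_A$ be the density of $(X_t)_{t\in A}$ at $z_A$ with respect to $\mu_A$. Then $p_A=\prod(1+h_{s,t})$, the product being over consecutive elements $s<t$ of $A$. Here $1+h_{s,t}$ is the transition density from $z_s$ to $z_t$. Each step of the chain contracts total variation by $\gamma=1-1/\kappa$, so $|h_{s,t}|\le\kappa\gamma^{t-s-1}$. Let $h_A$ be the product of the $h_{s,t}$ over the same pairs.

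We work with commuting symbols $a_t$ satisfying $a_t^2=0$, and write $a_A=\prod_{t\in A}a_t$. Put
\[
F_t=\sum_{A\subset[t]}p_Aa_A,\qquad
\Gamma_{s,t}=\sum_{\min A=s,\ \max A=t}h_Aa_A,\qquad R_t=F_t/F_{t-1}.
\]
Expand the product defining $p_A$ and separate the last run of factors $h$. This gives $F_t=(1+a_t)F_{t-1}+\sum_{s<t}\Gamma_{s,t}F_{s-1}$, that is,
\begin{equation}\label{eq:R}
R_t=1+a_t+\sum_{s<t}\Gamma_{s,t}\,(R_s\cdots R_{t-1})^{-1}.
\end{equation}
Every monomial of $R_t-1$ contains $a_t$, so $\log R_t=R_t-1$. Thus
\[
\log F_n=\sum_t(R_t-1)=\sum_ta_t+\sum_{|A|\ge2}c_Aa_A,
\]
where $c_A$ is the coefficient of $a_A$ in $R_{\max A}$.

Choose $\lambda>1$ and $0<\epsilon\le1-1/\lambda$ with $\gamma\lambda<1-\epsilon$. For $r>0$ define
\[
\Big[\sum_Af_Aa_A\Big]_t=\sum_A|f_A|\,r^{|A|}\lambda^{(t-\min A)_+},\qquad\min\emptyset=\infty .
\]
These norms are submultiplicative and satisfy $[f]_s\le[f]_t\le\lambda^{t-s}[f]_s$ for $s\le t$. Summing over the interior points of $A$ gives $[\Gamma_{s,t}]_s\le r^2\kappa(\gamma+r\kappa)^{t-s-1}$. If $[R_u-1]_u\le\epsilon$ for all $u<t$, then \eqref{eq:R} yields
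\[
[R_t-1]_t\le r+r^2\kappa\sum_{l\ge1}\Big(\frac\lambda{1-\epsilon}\Big)^l(\gamma+r\kappa)^{l-1}\le\epsilon,
\]
provided that $r=r(\kappa)$ is small. So this bound holds for every $t$. A set $A$ containing $u$ has $\min A\le u\le\max A$. Hence
\begin{equation}\label{eq:cum}
\sum_{A\ni u,\ |A|\ge2}r^{|A|}|c_A|\le\epsilon\sum_{t\ge u}\lambda^{u-t}\le1 .
\end{equation}

\emph{Nonnegativity of $Q_x$.} In the decomposition of $P$, the density of the $A$-component at $z_A$ is the coefficient of $a_A$ in
\[
F_n\prod_t(1-a_t)=\exp\Big(\sum_{|D|\ge2}c_Da_D\Big).
\]
The corresponding density $u_A$ for $P^{-1}$ is therefore the coefficient of $a_A$ in $\exp(-\sum_{|D|\ge2}c_Da_D)$. With $\tau=\rho/(1-\rho)$,
\begin{align*}
Q_x&=\sum_A\rho^{|A|}u_A\mu_A\otimes\bigotimes_{t\notin A}\big((1-\rho)\mu_t+\rho\delta_{x_t}\big)\\
&=\sum_D\rho^{n-|D|}(1-\rho)^{|D|}\,\Xi_D\,\mu_D\otimes\delta_{x_{D^c}},
\qquad \Xi_D=\sum_{A\subset D}\tau^{|A|}u_A .
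\end{align*}
Thus $\Xi_D$ is the sum, over families of disjoint subsets $A\subset D$ of size at least two, of $\prod(-\tau^{|A|}c_A)$.

Let $2\tau\le r$. We show that $\Xi_D\ge\Xi_{D\setminus\{u\}}/2>0$ for $u\in D$, by the induction on $|D|$ that is usual for polymer models (Dobrushin, 1996). We have $\Xi_\emptyset=1$ and
\[
\Xi_D=\Xi_{D\setminus\{u\}}-\sum_{u\in A\subset D,\ |A|\ge2}\tau^{|A|}c_A\,\Xi_{D\setminus A}.
\]
The induction hypothesis gives $0<\Xi_{D\setminus A}\le2^{|A|-1}\Xi_{D\setminus\{u\}}$. By \eqref{eq:cum}, the sum is at most $\Xi_{D\setminus\{u\}}/2$ in absolute value. This proves the claim, and so $Q_x\ge0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:markov}]
For fixed $n$, each of $P$ and $\mu$ has a bounded density with respect to the other. Truncating the terms of $V$ therefore reduces the proof to bounded $V$. Since $V_A=0$ for $|A|>d$,
\[
V^*_\rho(X^*)-\E V(X)=\sum_{k=1}^d\rho^kV^{(k)}.
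\]
Apply Theorem \ref{thm:markov} with $\Phi(v)=|v-\E V(X)|^p$. Its second inequality gives the upper bound in (i). Its first inequality bounds the $L^p$ norm of the displayed polynomial by $\|V(X)-\E V(X)\|_p$ for all $\rho\in[0,\rho_0]$. Lagrange interpolation in $\rho$ then bounds each coefficient $V^{(k)}$, which gives the lower bound.

For $d=2$, the functions $V_A$ with $A\ne\emptyset$ depend on $P$ only through its marginals. Applying (i) to both $X$ and $X^*$ gives (ii).

In (iii), $V^{(k)}=\binom dk\sum W_k(i_1,\dots,i_k)\,\xi_{i_1}\cdots\xi_{i_k}$, where $\xi_t$ is the standardized version of $f(X^*_t)$. The moment estimate follows from (i), \eqref{eq:dec} and Theorem \ref{thm:ind}. The tail estimates follow from it as in the proof of that theorem.
\end{proof}

\begin{proof}[Proof of Propositions \ref{prop:np} and \ref{prop:spec}]
The weights of $V_n(t)$ and of $bV_n'(t)$ are $O((nb)^{-2})$ and are supported on a square of side at most $3nb$. Hence $|W|_{\rm op}\le|W|_2\le C/(nb)$ and $|W_{\{k\},\omega}|_2\le C(nb)^{-1/2}$. By Corollary \ref{cor:kernel}, both centered statistics have $L^q$ norm at most $C(\sqrt{q/(nb)}+q/(nb))$. The first term is absent when $H$ is degenerate.

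On an interval of length $b$, a function is bounded by its value at one endpoint plus the integral of the absolute value of its derivative. So the same $L^q$ bound holds for the supremum over such an interval. Cover $[0,1]$ by at most $2/b$ intervals and take $q=p+\log(1/b)$, for which $(2/b)^{1/q}\le C$. This proves Proposition \ref{prop:np}.

The weights of $\hat f(\lambda)$ and of $\hat f'(\lambda)/\ell$ are $O(1/n)$ and vanish for $|j-k|>\ell$. Hence $|W|_2\le C\sqrt{\ell/n}$ and $|W|_{\rm op}\le C\ell/n$. Apply Theorem \ref{thm:phys}, divide $[0,\pi]$ into $\ell$ equal intervals, and argue as above with $q=p+\log\ell$.
\end{proof}

\section*{References}
\small
\begin{list}{}{\leftmargin=1.5em \itemindent=-1.5em \itemsep=0pt}
\item Adamczak, R. (2006). Moment inequalities for $U$-statistics. \emph{Ann. Probab.} \textbf{34}.
\item Adamczak, R. (2015). A note on the Hanson--Wright inequality for random vectors with dependencies. \emph{Electron. Commun. Probab.} \textbf{20}.
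\item Adamczak, R. and Lata{\l}a, R. (2012). Tail and moment estimates for chaoses generated by symmetric random variables with logarithmically concave tails. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} \textbf{48}.
\item Adamczak, R., Lata{\l}a, R. and Meller, R. (2020). Hanson--Wright inequality in Banach spaces. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} \textbf{56}.
\item Adamczak, R., Lata{\l}a, R. and Meller, R. (2021). Moments of Gaussian chaoses in Banach spaces. \emph{Electron. J. Probab.} \textbf{26}.
\item Adamczak, R. and Wolff, P. (2015). Concentration inequalities for non-Lipschitz functions with bounded derivatives of higher order. \emph{Probab. Theory Related Fields} \textbf{162}.
\item Aden-Ali, I. (2025). On the injective norm of sums of random tensors and the moments of Gaussian chaoses. arXiv preprint.
\item Arcones, M. A. and Gin\'e, E. (1993). On decoupling, series expansions, and tail behavior of chaos processes. \emph{J. Theoret. Probab.} \textbf{6}.
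\item de la Pe\~na, V. H. (1992). Decoupling and Khintchine's inequalities for $U$-statistics. \emph{Ann. Probab.} \textbf{20}.
\item Dobrushin, R. L. (1996). Estimates of semi-invariants for the Ising model at low temperatures. \emph{Amer. Math. Soc. Transl. Ser. 2} \textbf{177}.
\item Duchemin, Q., De Castro, Y. and Lacour, C. (2023). Concentration inequality for $U$-statistics of order two for uniformly ergodic Markov chains. \emph{Bernoulli} \textbf{29}.
\item Gin\'e, E. and Koltchinskii, V. (2006). Concentration inequalities and asymptotic results for ratio type empirical processes. \emph{Ann. Probab.} \textbf{34}.
\item Gin\'e, E., Lata{\l}a, R. and Zinn, J. (2000). Exponential and moment inequalities for $U$-statistics. In \emph{High Dimensional Probability II}. Birkh\"auser.
\item Giraitis, L. and Surgailis, D. (1986). Multivariate Appell polynomials and the central limit theorem. In \emph{Dependence in Probability and Statistics}. Birkh\"auser.
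\item Gluskin, E. D. and Kwapie\'n, S. (1995). Tail and moment estimates for sums of independent random variables with logarithmically concave tails. \emph{Studia Math.} \textbf{114}.
\item Hanson, D. L. and Wright, F. T. (1971). A bound on tail probabilities for quadratic forms in independent random variables. \emph{Ann. Math. Statist.} \textbf{42}.
\item Huang, K. H., Austern, M. and Orbanz, P. (2024). Gaussian universality for approximately polynomial functions of high-dimensional data. arXiv:2403.10711.
\item Kolesko, K. and Lata{\l}a, R. (2015). Moment estimates for chaoses generated by symmetric random variables with logarithmically convex tails. \emph{Statist. Probab. Lett.} \textbf{107}.
\item Lata{\l}a, R. (1997). Estimation of moments of sums of independent real random variables. \emph{Ann. Probab.} \textbf{25}.
\item Lata{\l}a, R. (1999). Tail and moment estimates for some types of chaos. \emph{Studia Math.} \textbf{135}.
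\item Lata{\l}a, R. (2006). Estimates of moments and tails of Gaussian chaoses. \emph{Ann. Probab.} \textbf{34}.
\item Lata{\l}a, R. and Strzelecka, M. (2018). Comparison of weak and strong moments for vectors with independent coordinates. \emph{Mathematika} \textbf{64}.
\item Liu, M., Yang, J. and Zhou, Z. (2025). Wasserstein and convex Gaussian approximations for non-stationary time series of diverging dimensionality. arXiv:2506.08723.
\item Meller, R. (2019). Tail and moment estimates for a class of random chaoses of order two. \emph{Studia Math.} \textbf{249}.
\item Pisier, G. (1978). Les in\'egalit\'es de Khintchine--Kahane, d'apr\`es C. Borell. \emph{S\'eminaire sur la G\'eom\'etrie des Espaces de Banach}, \'Ecole Polytechnique.
\item Shen, Y., Han, F. and Witten, D. (2020). Exponential inequalities for dependent $V$-statistics via random Fourier features. \emph{Electron. J. Probab.} \textbf{25}.
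\item Wu, W. B. (2005). Nonlinear system theory: Another look at dependence. \emph{Proc. Natl. Acad. Sci. USA} \textbf{102}.
\item Zhang, D. and Wu, W. B. (2021). Convergence of covariance and spectral density estimates for high-dimensional locally stationary processes. \emph{Ann. Statist.} \textbf{49}.
\item Zhou, Z. (2014). Inference of weighted $V$-statistics for nonstationary time series and its applications. \emph{Ann. Statist.} \textbf{42} 87--114.
\end{list}

\end{document}
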